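# The main conjecture for elliptic curves at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove the cyclotomic main conjecture of Kato and Perrin-Riou at $p=2$ for every elliptic curve over $\mathbb Q$ with good supersingular reduction at $2$. We also prove it, whatever the reduction, for every curve with non-integral $j$-invariant and no rational point of order $2$. The equality is integral, and equivariant over all real abelian $2$-extensions. We deduce the $2$-part of the Birch and Swinnerton-Dyer formula in rank zero over these fields, and the order of the Shafarevich–Tate group along the $\mathbb Z_2$-extension.*

The main conjecture says that the modular symbols of an elliptic curve $E/\mathbb Q$ determine its arithmetic along a cyclotomic tower. Kato [13] proved one divisibility. In [19], Perrin-Riou combined it with computations to verify the conjecture for many curves at odd supersingular primes. For odd $p$, the other divisibility is now known under hypotheses on the conductor or the residual representation ([22], [3], [6]).

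Much less is known at $p=2$. Kato's divisibility is available only after inverting $2$, and the real places contribute to the cohomology. Curves with complex multiplication can be studied with elliptic units [12]. For curves supersingular at $2$, Kurihara and Otsuki [17] treated a case where $L(E,1)/\Omega$ is odd, Sprung [23] constructed signed $L$-functions, and Adachi [1] proved a Kida formula assuming $\mu=0$. Burungale and Tian [4] obtained an equality at the augmentation ideal. A recent preprint of OpenAI [18] proves the $2$-part of the Birch and Swinnerton-Dyer formula over $\mathbb Q$ in Selmer corank at most one.

Here we prove the whole conjecture at $2$ for the curves described in the abstract, **with no hypothesis on the rank and without inverting $2$** (Theorem 3.2.2). We first prove the integral, equivariant divisibility. A real quadratic character is congruent to $1$ modulo $2$, so equality can then be tested on a single twist of rank zero. That test is our only use of [18], which is unrefereed. We obtain nothing new for odd $p$.

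Testing a divisibility at one character is the method of [19, Prop. 3.3.1]. Transport by congruences goes back to Greenberg and Vatsal [9], and [18] transports the formula over $\mathbb Q$ between positive twists. The generation of homology by symbols with prime-power denominator is an idea of Kim and Sun [14]. The local points of §4.1 are a variant of those of [15], [16] and [23].

## 1. Modular symbols with denominator a power of 2

**1.1.** Throughout, $E/\mathbb Q$ is an elliptic curve of conductor $N$ with $E(\mathbb Q)[2]=0$. Thus some element of $G_{\mathbb Q}$ acts on $E[2]$ with order $3$. This is automatic if $E$ is supersingular at $2$, since $G_{\mathbb Q_2}$ then maps onto $GL_2(\mathbb F_2)$ [21].

Let $f=\sum a_nq^n$ be the newform of $E$, $T$ its $2$-adic Tate module, and $\omega$ a Néron differential. Put $\Omega=\int_{E(\mathbb R)}|\omega|$ and
$$[r]=\frac2\Omega\,\mathrm{Re}\int_{i\infty}^r2\pi if(\tau)\,d\tau\in\mathbb Q .$$
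The formula $\varrho(\delta)=\frac2\Omega\mathrm{Re}\int_\delta\omega$ defines a surjection $H_1(E(\mathbb C),\mathbb Z)\to\mathbb Z$. Up to sign, it is the only one invariant under complex conjugation. We write $a\sim b$ if $a/b$ is a $2$-adic unit.

Let $\pi:X_0(N)\to E$ be a parametrization of minimal degree. Its Manin constant $c_\pi$ is an integer (Edixhoven). The image of $H_1(X_0(N),\mathbb Z_2)$ in $T$ is a stable lattice, hence some $2^kT$, and $k=0$ by minimality.

The map $H_1(X_1(N),\mathbb Z)\to E[2]$ is also onto. Otherwise it would be zero, and $E[2]$ would be a quotient of the group of diamond operators, on which $G_{\mathbb Q}$ acts trivially. Hence
$$c_\pi([\gamma0]-[0])\ \text{ is odd for some }\gamma\in\Gamma_1(N).\tag{1}$$

**1.2.** Put $A=\mathbb Z[1/2]$, and let $N'$ be the odd part of $N$. Let $G\subset GL_2(A)$ be the group of matrices with lower left entry in $N'A$. An *edge* is a pair $(g\infty,g0)$ with $g\in G$. If $(s,r)$ is an edge and $N$ divides the denominator of $s$, then $(s,r)$ is $\Gamma_0(N)$-equivalent to $(\infty,x)$ for some $x\in A$.

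Let $y\ne y'$ lie in $A$. For $j$ sufficiently divisible, $c=(1-2^j)/(y'-y)$ lies in $N'A$. Put
$$s_j=\frac{yc+1}{c}=\frac{y'-2^jy}{1-2^j}.\tag{2}$$
Then $(s_j,y)$ and $(s_j,y')$ are edges, the determinants being $1$ and $2^j$. Moreover $s_j\to y'$ in $\mathbb P^1(\mathbb Q_2)$.

**1.2.1. Proposition.** *There is $x\in A$ with $c_\pi([x]-[0])\notin2\mathbb Z_2$.*

*Proof.* Suppose not, and put $\Phi(r,r')=c_\pi([r']-[r])\bmod 2\mathbb Z_2$. Let $U\subset\mathbb P^1(\mathbb Q_2)$ be the open set of points whose denominator is divisible by $N/N'$. If $(s,r)$ and $(s,r')$ are edges with $s\in U$, then $\Phi(r,r')=0$ by $\Gamma_0(N)$-invariance.

Let $g\in G$ and $x\in A$. Choose $y'\in A\setminus\{0,x\}$ with $gy'\in U$, and apply (2) with $y=0$ and with $y=x$. For large $j$ we have $gs_j\in U$, so $\Phi(g0,gy')=\Phi(gx,gy')=0$.

Thus $g\mapsto\Phi(0,g0)$ is invariant under right multiplication by the upper unipotent matrices of $G$. It is also invariant under the lower ones, which fix $0$. By the theorem of Vaserstein and Liehl [24], these matrices generate the group of elements of $G\cap SL_2(A)$ with diagonal entries $\equiv1 \bmod N'$. That group contains $\Gamma_1(N)$, which contradicts (1). ∎

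## 2. The arithmetic module

**2.1. Definition.** Let $\mathbb Q_\infty=\bigcup\mathbb Q_n$ be the cyclotomic $\mathbb Z_2$-extension and $\Lambda$ its Iwasawa algebra. Put $\mathcal O=\Lambda/2=\mathbb F_2[[X]]$ and $\mathbb F=\mathbb F_2((X))$.

In what follows, $F$ is a totally real abelian pro-$2$ extension of $\mathbb Q$ that is a finite extension of $\mathbb Q_\infty$. The finite set of primes $S$ contains those dividing $2N$ and those ramified in $F$. We write $G_S$ for the Galois group of the maximal extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$.

We have $\mathcal G=\mathrm{Gal}(F/\mathbb Q)\simeq\Gamma\times\Delta$, with $\Gamma\simeq\mathbb Z_2$ and $\Delta$ a finite $2$-group. The ring $R=\mathbb Z_2[[\mathcal G]]$ is local. Let $\mathfrak q$ be the kernel of $R\to\mathcal O$. Since $R/2\simeq\mathcal O[\Delta]$ injects into its localization at $\mathfrak q$,
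$$R[1/2]\cap R_{\mathfrak q}=R.\tag{3}$$

Let $G_S$ act on $R$ by the inverse of the tautological character, and put
$$C=C_{F,S}=\mathrm{Cone}\big(R\Gamma(G_S,T\otimes R)\to(\tau_{\ge2}R\Gamma(\mathbb R,T))\otimes R\big)[-1].$$
This complex is built by triangles from compactly supported cohomology, local cohomology at the primes of $S$, and $(\tau_{\le1}R\Gamma(\mathbb R,T))\otimes R$. It is therefore perfect and commutes with change of coefficients [8, §1.6].

The module $H^1=H^1(C)$ is the Iwasawa cohomology of $T$ over $F$. The module $H^2(C)$ is the kernel of localization at $\infty$ on $H^2(G_S,T\otimes R)$. Higher cohomology vanishes by the Poitou–Tate theorem. Since $E(\mathbb Q)[2]=0$, the Euler characteristic formula shows that $C$ is represented by a map $R^{a+1}\to R^a$ in degrees $1$ and $2$.

Let $\mathbf w=\mathbf w_{F,S}\in H^1$ be the vector of signed maximal minors of this map. It is well defined up to $R^\times$, and we call $R\mathbf w$ the *arithmetic module*. Its formation commutes with shrinking $F$. By the localization triangle, adding a prime $\ell$ to $S$ multiplies $\mathbf w$ by
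$$P_\ell=1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\epsilon_\ell\ell^{-1}\sigma_\ell^{-2}.$$
Here $\sigma_\ell$ is the Frobenius, and $\epsilon_\ell$ is $1$ if $\ell\nmid N$ and $0$ otherwise. The image of $P_\ell$ in $\mathcal O$ is nonzero for every odd $\ell$, because that of $\sigma_\ell$ is transcendental over $\mathbb F_2$.

**2.2. The arithmetic Birch and Swinnerton-Dyer formula.** Let $K\subset F$ be finite over $\mathbb Q$, with group $G_K^{\mathbb Q}$. Put $\mathrm{Tam}(E/K)=\prod_{v\nmid\infty}c_v|\omega/\omega_v|_v$, where $\omega_v$ is a Néron differential over $K_v$. Let $d_K$ be the discriminant of $K$. Let $\mathbf w_K$ be the image of $\mathbf w$ at level $K$, and write $\exp^*\mathbf w_K=e\,\omega$ with $e\in K\otimes\mathbb Q_2$.

**2.2.1. Proposition.** *If $\mathrm{Sel}_{2^\infty}(E/K)$ is finite, then*
$$\sqrt{d_K}\prod_\chi\sum_{\sigma}\chi(\sigma)\sigma e\ \sim\ \#Ш(E/K)[2^\infty]\cdot\mathrm{Tam}(E/K)\prod_{v\mid S}L_v(E/K,1)^{-1},$$
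*where $\sigma$ runs over $G_K^{\mathbb Q}$ and $\chi$ over its characters.*

*Proof.* Put $R_K=\mathbb Z_2[G_K^{\mathbb Q}]$ and $C_K=C\otimes^L_RR_K$. We have $E(K)[2]=0$, so the Poitou–Tate sequence reads
$$0\to H^1(C_K)\to\bigoplus_{v\mid2}\frac{H^1(K_v,T)}{E(K_v)\hat\otimes\mathbb Z_2}\to Ш[2^\infty]^\vee\to H^2(C_K)\to\bigoplus_{v\mid S}H^2(K_v,T)\to0 .$$
The group $H^2(K_v,T)$ has order $t_v=\#E(K_v)[2^\infty]$. So $H^2(C_K)$ is finite, and the definition by minors gives $[H^1(C_K):R_K\mathbf w_K]=\#H^2(C_K)$.

Let $\mathcal L=\log_\omega E(K\otimes\mathbb Q_2)$. By [2], $\exp^*$ identifies the second term of the sequence with the dual $\mathcal L^*$ of $\mathcal L$ under the trace form. Hence
$$[\mathcal L^*:R_Ke]=\#Ш[2^\infty]\prod_{v\mid S}t_v .$$
Give $\mathcal O_K\otimes\mathbb Z_2$ volume $1$. By the group determinant formula, the left side is $\sim\mathrm{vol}(\mathcal L)^{-1}\sqrt{d_K}\prod_\chi\sum_\sigma\chi(\sigma)\sigma e$. Integrating $|\omega|$ over $E(K_v)$ gives
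$$\mathrm{vol}(\mathcal L)\prod_{v\mid2}t_v\sim\prod_{v\mid2}c_v|\omega/\omega_v|_vL_v(1)^{-1},\qquad t_v\sim c_v|\omega/\omega_v|_vL_v(1)^{-1}\quad(v\nmid2).$$
The formula follows. ∎

## 3. The main conjecture and Kato's theorem

**3.1. The zeta element.** The subscript $S$ on an $L$-function removes the Euler factors in $S$. Let $\Xi$ be the set of characters of $G_{\mathbb Q_2}$ that are quotients of $T(-1)\otimes\overline{\mathbb Q}_2$. It has at most two elements, and their Hodge–Tate weights are distinct.

**3.1.1. Theorem** (Kato). *1) The module $H^2(C)$ is torsion. There is a unique $\mathbf z=\mathbf z_{F,S}\in H^1[1/2]$ such that, at every finite level $K$, we have $\exp^*\mathbf z_K=e\,\omega$ with $e\in K$ and*
$$\sum_\sigma\chi(\sigma)\sigma e=L_S(E,\chi,1)/\Omega\quad\text{for all }\chi .$$
*For $F=\mathbb Q_\infty$ there is likewise $\mathbf z_2\in H^1[1/2]$ with only the factor at $2$ removed, and $\mathbf z=\big(\prod_{\ell\in S,\ \ell\ne2}P_\ell\big)\mathbf z_2$.*

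*2) Write $\mathbf z=u\,\mathbf w$, with $u=u_{F,S}$ in the total fraction ring of $R$. On $\mathrm{Spec}\,R[1/2]$, the poles of $u$ are at most simple. They occur only at characters of $\mathcal G$ whose restriction to $G_{\mathbb Q_2}$ lies in $\Xi$.*

These are Theorems 12.4 and 12.5 (1)–(3) of [13], applied to the twists of $f$; they allow $p=2$. The possible poles come from the local term in 12.5 (3). Passing from $\mathbb Z[1/2]$ to $\mathbb Z[1/S]$ multiplies both sides by the same Euler factors. Note that $u$ is compatible, up to units, with changes of $F$ and $S$.

**3.1.2. Proposition.** *The elements $\mathbf z$ and $\mathbf z_2$ lie in $H^1$.*

*Proof.* Choose $m$ odd, with prime factors in $S$, such that $F\subset F_1=\mathbb Q(\mu_{2^\infty m})$. Let $\delta^\pm$ generate $H_1(E(\mathbb C),\mathbb Z)^\pm$.

Kato's lattice $V_{\mathbb Z_2}(f)(1)$ is homothetic to $T$, since $E[2]$ is irreducible. So his integral classes attached to elements of $SL_2(\mathbb Z)$ [13, 8.1.3 and Theorems 6.6, 9.7, 13.6] give the following. For each $\gamma\in H^1(E(\mathbb C),\mathbb Z)$ there is a class $\mathbf y_\gamma$ in the Iwasawa cohomology of $T$ over $F_1$ whose character sums, formed as in 3.1.1, are
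$$\chi^{-1}(\nu)\,L_S(E,\chi,1)\,\langle\gamma,\delta^\pm\rangle\Big/\!\int_{\delta^\pm}\omega,\qquad\pm=\chi(-1).$$
Here $\nu$ is a product of two factors $b^2-b\sigma_b$, with $b>1$ prime to $S$.

If $E(\mathbb R)$ is connected, then $\Omega=\int_{\delta^+}\omega$. Take $\langle\gamma,\delta^+\rangle=1$. The corestriction of $\mathbf y_\gamma$ to $F$ is $\nu\mathbf z$.

Otherwise $\Omega=2\int_{\delta^+}\omega$, and $(\delta^+,\delta^-)$ is a basis. Take $\langle\gamma,\delta^+\rangle=1$ and $\langle\gamma,\delta^-\rangle=0$. All dual exponentials of $(1-\sigma_{-1})\mathbf y_\gamma$ vanish. This class is therefore zero, because the Iwasawa cohomology over $F_1$ is torsion-free of rank one on each branch [13, 12.4], and on no branch do all the $L$-values vanish [20]. As $H^0(K,T)=0$ for every number field $K$, the class $\mathbf y_\gamma$ descends to the real subfield of $F_1$. Descent halves the character sums, so corestriction to $F$ again gives $\nu\mathbf z$.

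Now $\nu\notin\mathfrak q$, and $H^1$ is the kernel of $R^{a+1}\to R^a$. So (3) gives $\mathbf z\in H^1$. The same argument applies to $\mathbf z_2$, since $P_\ell\notin\mathfrak q$. ∎

**3.2. The main conjecture.**

**3.2.1. Conjecture.** *$R\,\mathbf z_{F,S}=R\,\mathbf w_{F,S}$; that is, $u\in R^\times$.*

For $F=\mathbb Q_\infty$, let $Ш^2$ be the kernel of localization of $H^2(G_S,T\otimes\Lambda)$ at all places of $S\cup\{\infty\}$. The conjecture then says
$$\mathrm{char}_\Lambda(H^1/\Lambda\mathbf z_2)=\mathrm{char}_\Lambda Ш^2\cdot\mathrm{char}_\Lambda H^2(\mathbb Q_2,T\otimes\Lambda).$$
The last factor is trivial for good reduction. This is Kato's Conjecture 12.10 over $\mathbb Q_\infty$ with the prime $(2)$ included. Applying Perrin-Riou's regulator to $\mathbf z_2$ turns it into the form stated in [19, 3.1.1].

**3.2.2. Theorem.** *Conjecture 3.2.1 holds for all $F$ and $S$ in each of the following cases:*

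*(a) $E$ has good supersingular reduction at $2$;*

*(b) $E(\mathbb Q)[2]=0$, and some twist $E^{(D)}$ with $D>0$ has root number $+1$.*

The condition on root numbers holds whenever $j(E)\notin\mathbb Z$. Indeed, take a prime $\ell$ in the denominator of $j(E)$, and take $D>0$ to be a square at the other bad primes. One can make $E^{(D)}$ either split or non-split multiplicative at $\ell$, and the two choices give opposite signs.

We shall use the following case of [18, Theorem 1.1].

**3.2.3. Theorem** (OpenAI). *If $E'/\mathbb Q$ is an elliptic curve with $L(E',1)\ne0$, then*
$$L(E',1)/\Omega_{E'}\sim\#Ш(E'/\mathbb Q)\cdot\mathrm{Tam}(E'/\mathbb Q)/\#E'(\mathbb Q)^2.$$

## 4. $\mu$-invariants

**4.1. The zeta element modulo 2.** By Honda [11, Theorem 9], the formal group $\hat E$ is strictly isomorphic over $\mathbb Z_2$ to the one with logarithm $\sum a_nY^n/n$. The functional equation lemma [10, §2.2] then gives, for $B\in Y\mathbb Q_2[[Y]]$,
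$$2B(Y)-a_2B(Y^2)+\epsilon_2B(Y^4)\in2\mathbb Z_2[[Y]]\ \Longrightarrow\ \exp_{\hat E}\circ B\in\mathbb Z_2[[Y]].\tag{4}$$

Let $\varphi$ be the substitution $Y\mapsto(1+Y)^2-1$. Put
$$b=(1+Y)+(1+Y)^{-1}-2,\qquad B=\sum_{k\ge0}a_{2^k}2^{-k}\varphi^k(b).$$
Since $b$ has a double zero at $0$, this series converges on the open unit disc. We have $B'\in\mathbb Z_2[[Y]]$ and $2B-a_2\varphi B+\epsilon_2\varphi^2B=2b$.

Since $2^i/i!\in2\mathbb Z_2$ for $i\geq 1$, Taylor's formula gives $\varphi^kB\equiv B(Y^{2^k})\bmod 2$. So (4) applies. For $x\in2^{-n-2}\mathbb Z$, put
$$d_x=(\exp_{\hat E}\circ B)(e^{2\pi ix}-1).$$
As $B$ is invariant under $1+Y\mapsto(1+Y)^{-1}$, this point is defined over $\mathbb Q_n\otimes\mathbb Q_2$. We have $\sigma_md_x=d_{mx}$.

For a norm-compatible system $\mathbf y=(\mathbf y_n)$ with coefficients in $T$ or $E[2]$, let $\mathrm{Col}(\mathbf y)(x)$ be the local Tate pairing of $d_x$ with $\mathbf y_n$. This is a function on $A/\mathbb Z$.

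**4.1.1. Proposition.** *Up to a fixed sign, $\mathrm{Col}(\mathbf z_2)(x)=[x]-[0]$. Consequently $c_\pi$ is odd and $\mathbf z_2\notin2H^1$.*

*Proof.* If $\exp^*\mathbf z_{2,n}=e\,\omega$, the pairing is $\mathrm{Tr}(e\log_\omega d_x)$. By Fourier inversion, $\Omega\,\sigma_re$ is the value at $s=1$ of $\sum_{m\equiv\pm r\ (2^{n+2})}a_mm^{-s}$. The trace is therefore the value at $s=1$ of
$$\frac1\Omega\sum_{k\ge0}\ \sum_{m\ \mathrm{odd}}\frac{a_{2^k}a_m}{(2^km)^s}\big(2\cos(2\pi2^kmx)-2\big),$$
which is $[x]-[0]$. The rest follows from Proposition 1.2.1. ∎

The same calculation gives $\mathrm{Col}(\mathbf z_{\mathbb Q_\infty,S})$, with $f$ replaced by the form $f_S$ obtained by deleting the $a_m$ with $m$ divisible by an odd prime of $S$.

**4.1.2. Lemma.** *Suppose $E$ is supersingular at $2$. Then $[x]\in\mathbb Z_2$ for $x\in A$, and for every large $n$ some $x$ of order $2^n$ in $A/\mathbb Z$ has $[x]$ odd. Moreover no power of $X$ kills $\mathrm{Col}(\mathbf z_2)\bmod 2$.*

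*Proof.* The Hecke relation at $2$ is
$$[x]+[x+\tfrac12]=a_2[2x]-[4x].\tag{5}$$
It gives $[\frac12]-[0]=(a_2-3)[0]$, whence the integrality. Put $\theta(x)=[x]\bmod 2$, so that $\theta(x)+\theta(x+\frac12)=\theta(4x)$.

Suppose $\theta$ vanishes on the elements of order $2^n$ for infinitely many $n$. By this relation, there is $i\in\{1,2\}$ such that it does so for all $n\equiv i\bmod 2$. Let $y$ have any order $2^n\ge8$. Apply (2) with $y'=y+2^{-i}$ and $j$ large and even. The determinants of primitive integer vectors show that the two edges are $\Gamma_0(N)$-equivalent to edges $(\infty,x)$ with $x$ of order $2^{2n-i}$ and $2^{2n-i+j}$. So $\theta(y)=\theta(y+2^{-i})$.

It follows that $\theta(y)=\theta(y+\frac12)$, and so $\theta(4y)=0$. Hence $\theta=0$, contrary to 4.1.1.

Finally, if a power of $X$ killed $\theta-\theta(0)$, then $\theta$ would be invariant under an open subgroup of $\mathbb Z_2^\times$. For all $x$ of large order we would get $\theta(4x)=\theta(x)+\theta(x+\frac12)=0$, which has just been excluded. ∎

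**4.2. The arithmetic module modulo 2.** The next argument uses only the norm relation for one auxiliary quadratic field. It amounts to computing a tame height pairing in the style of Mazur and Tate.

**4.2.1. Proposition.** *$H^2(C\otimes^L_R\mathbb F)=0$.*

*Proof.* Let $\kappa:G_S\to\mathcal O^\times$ be the character by which $G_S$ acts on $\mathcal O$. Put $M=E[2]\otimes\mathcal O(\kappa)$ and $M'=E[2]\otimes\mathcal O(\kappa^{-1})$. The Weil pairing gives $\langle\ ,\ \rangle:M\times M'\to\mathcal O$.

The image $L$ of $H^1(\mathbb R,T)$ in $H^1(\mathbb R,E[2])$ is the Kummer image, so it is its own orthogonal complement. The module $H^1(C\otimes^L\mathcal O)$ consists of the classes of $H^1(G_S,M)$ that lie in $L\otimes\mathcal O$ at $\infty$. By 4.1.1 it contains the nonzero reduction $z$ of $\mathbf z_{\mathbb Q_\infty,S}$.

Suppose the proposition is false. Then this module has rank at least $2$. In the Poitou–Tate formula comparing its rank with that of the dual Selmer module, the local terms are $2$ at the prime $2$, $0$ at odd primes and $-1$ at $\infty$. So there is a nonzero $y\in H^1(G_S,M')$ that is trivial at the primes of $S$ and lies in $L\otimes\mathcal O$ at $\infty$. Neither $z$ nor $y$ is torsion, since $E(\mathbb Q)[2]=0$.

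Call $g\in G_S$ *admissible* if it has order $3$ on $E[2]$ and fixes $\sqrt{-1}$ and $\sqrt r$ for all $r\in S$. Squaring an element of order $3$ on $E[2]$ gives an admissible $g_0$. As $g_0-1$ is invertible on $M$ and $M'$, we may choose cocycles with $z(g_0)=y(g_0)=0$.

The class $z\cup y\in H^2(G_S,\mathcal O)$ is trivial at every place of $S\cup\{\infty\}$. It therefore vanishes, because $\mathcal O$ is a product of copies of $\mu_2$ and $\mathrm{Pic}\,\mathbb Z[1/S]=0$. Write $z\cup y=dh$, that is,
$$h(st)=h(s)+h(t)+\langle z(s),s\,y(t)\rangle.\tag{6}$$

*Claim: if $g$ is admissible and $z(g)=y(g)=0$, then $h(g)=0$.*

Fix $n$. By Chebotarev's theorem, choose $\ell\notin S$ with an admissible Frobenius element $g'$ at which $z,y,h$ take the same values modulo $X^n$ as at $g$. The character $\chi:G_{S\cup\{\ell\}}\to\mathbb F_2$ of $\mathbb Q(\sqrt\ell)$ is locally trivial on $S\cup\{\infty\}$. Since $a_\ell$ is odd, $P_\ell$ is a unit.

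The zeta element of $\mathbb Q_\infty(\sqrt\ell)$ is integral by 3.1.2, and its corestriction reduces to $P_\ell z$. Write $\mathbb F_2[\mathbb Z/2]=\mathbb F_2[\varepsilon]$. Reducing this element modulo $2$ and dividing by $P_\ell$, we obtain a cocycle $z+\varepsilon\beta$. Here $d\beta=\chi\cup z$, and the class of $\beta$ at $\infty$ lies in $L\otimes\mathcal O$.

Thus $\beta\cup y+\chi\cup h$ is a $2$-cocycle with values in $\mathcal O$, and its local invariants add up to zero. They vanish on $S$, where $\chi$ and $y$ are trivial. They vanish at $\infty$, where $L$ is isotropic. On the decomposition group at $\ell$, both $z$ and $y$ vanish identically modulo $X^n$, and $h$ is an unramified homomorphism modulo $X^n$. As $\chi$ is ramified, the invariant at $\ell$ is $h(g')$ modulo $X^n$. So $h(g)\equiv0\bmod X^n$ for all $n$, which proves the claim.

Let $H\subset G_S$ be the kernel of the action on $M$ and $M'$. For $s,t\in H$, put $\Psi(s,t)=\langle z(s),y(t)\rangle$ and $k=sts^{-1}t^{-1}$. Then $z(k)=y(k)=0$, and (6) gives $h(k)=\Psi(s,t)+\Psi(t,s)$. The claim applies to $g_0$ and $kg_0$, and $h(kg_0)=h(k)+h(g_0)$. So $\Psi$ is symmetric.

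Choose $\gamma$ acting trivially on $E[2]$ with $\kappa(\gamma)\ne1$. Then
$$\kappa(\gamma)\Psi(s,t)=\Psi(\gamma s\gamma^{-1},t)=\Psi(t,\gamma s\gamma^{-1})=\kappa(\gamma)^{-1}\Psi(s,t),$$
so $\Psi=0$.

On the other hand, $\gamma$ is central in $G_S/H$ and acts by scalars different from $1$. Hence $H^1(G_S/H,M\otimes\mathbb F)=H^1(G_S/H,M'\otimes\mathbb F)=0$, and $z(H)$ and $y(H)$ are nonzero. They span stable subspaces of $M\otimes\mathbb F$ and $M'\otimes\mathbb F$. These two representations are irreducible, since $\mathbb F$ contains no primitive cube root of unity. So $\Psi\ne0$, a contradiction. ∎

## 5. Proof of the main conjecture

**5.1. The divisibility.** This paragraph uses neither [18] nor any hypothesis on signs.

**5.1.1. Theorem.** *If $E(\mathbb Q)[2]=0$, then $u_{F,S}\in R$ and $u_{F,S}\notin\mathfrak q$.*

*Proof.* By 4.2.1, $\mathbf w$ is a basis of $H^1_{\mathfrak q}$. By 3.1.2 and 4.1.1, so is $\mathbf z$. Thus $u\in R_{\mathfrak q}^\times$, and by (3) it remains to exclude the poles allowed by 3.1.1.

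Inertia at $2$ has finite index in $\mathcal G$. So only finitely many characters of $\mathcal G$ agree on inertia with an element of $\Xi$. Choose $\Pi\in\mathbb Z_2[[\Gamma]]$ with a simple zero at each of them. Suppose that $\eta$ is a pole of $u$, so that $\eta(\Pi u)\ne0$.

Let $q\notin S$ be a prime factor of $2^{2^k}+1$, with $k$ large. Let $K_q$ be the maximal real $2$-extension of $\mathbb Q$ in $\mathbb Q(\mu_q)$. Its group $\Delta'$ is unramified at $2$, with decomposition group $D_2$ of order $2^k$. Put $u'=u_{FK_q,S\cup\{q\}}$. By 3.1.1 and (3), $\Pi u'\in R[\Delta']$.

If a character $\psi$ of $\Delta'$ is nontrivial on $D_2$, then $\eta\psi$ does not restrict to an element of $\Xi$. So $\Pi u'$ vanishes at $\eta\psi$. It follows that $\eta(\Pi u')\in\mathbb Z_2[\eta][\Delta']$ is invariant under $D_2$, and its augmentation is divisible by $2^k$. But this augmentation is $\sim\eta(\Pi u)$. For large $k$ this is a contradiction. ∎

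The rings involved are local. So **the conjecture for all $(F,S)$ follows as soon as one $u_{F,S}$ takes a unit value at one character.**

**5.2. Case (b).** By Friedberg and Hoffstein [7, Theorem B], a twist of sign $+1$ can be replaced by one with nonzero central value and the same local behaviour at any finite set of places. So there is $D>0$ with $L(E^{(D)},1)\ne0$.

Take $F\ni\sqrt D$ and specialize along $\chi_D:R\to\mathbb Z_2$. The complex $C$ becomes the complex $C_{\mathbb Q}$ of $E^{(D)}$. The class $\mathbf z$ becomes a class with dual exponential $L_S(E^{(D)},1)\,\omega/\Omega$. Since $D>0$, the isomorphism $E\simeq E^{(D)}$ over $\mathbb Q(\sqrt D)$ identifies $\omega/\Omega$ with $\pm\omega_{E^{(D)}}/\Omega_{E^{(D)}}$.

The Selmer group of $E^{(D)}$ is finite [13, 14.2]. So 2.2.1 gives
$$\chi_D(u)\sim\frac{L(E^{(D)},1)}{\Omega_{E^{(D)}}\cdot\#Ш(E^{(D)}/\mathbb Q)\cdot\mathrm{Tam}(E^{(D)}/\mathbb Q)} .$$
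This is a unit by 3.2.3. ∎

**5.3. Case (a).** All positive twists of $E$ may have sign $-1$, so we first change the curve.

**5.3.1. Lemma.** *There are a curve $E'/\mathbb Q$ and an isomorphism of Galois modules $\iota:E[2]\to E'[2]$ such that:*

- *$j(E')\notin\mathbb Z$;*
- *$E'$ has good reduction at $2$, with the same $a_2$ as $E$;*
- *$\iota$ lifts to an isomorphism $H_1(E(\mathbb C),\mathbb Z)\simeq H_1(E'(\mathbb C),\mathbb Z)$ commuting with complex conjugation.*

*Proof.* Write $E:y^2=g(x)$ with $g$ a monic cubic, and consider
$$E_t:\ y^2=(1+tx)^3\,g\big(x/(1+tx)\big).$$
The map $\alpha\mapsto\alpha/(1-t\alpha)$ on roots defines $\iota$. The last two conditions hold by continuity if $t\in\mathbb Q$ is close to $0$ in $\mathbb Q_2$ and in $\mathbb R$. Require also that $1/t$ be a root of $g$ modulo some large prime. Then $E_t$ has multiplicative reduction at that prime. ∎

Take $F=\mathbb Q_\infty$, and take $S$ suitable for both curves. A bar denotes reduction modulo $2$, and primes denote the objects attached to $E'$. By the third condition, $\iota$ identifies $C\otimes^L\mathcal O$ with $C'\otimes^L\mathcal O$, and $\bar\varrho$ with $\bar\varrho'$. In particular $\mathcal O\bar{\mathbf w}=\mathcal O\bar{\mathbf w}'$. Case (b) applies to $E'$, so it suffices to show that $\bar{\mathbf z}=\bar{\mathbf z}'$.

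By (4), there is a strict isomorphism $\hat E\simeq\hat E'$ over $\mathbb Z_2$, and it carries $d_x$ to $d'_x$. It induces $\iota$ on $\hat E[2]=E[2]$, because this $G_{\mathbb Q_2}$-module has no nontrivial automorphism. So the two maps $\mathrm{Col}$ agree modulo $2$.

By 4.2.1, the module $H^1(C\otimes^L\mathcal O)$ is free of rank one. By 4.1.2, $\mathrm{Col}$ is injective on it. We are reduced to comparing the two nonzero functions $\mathrm{Col}(\bar{\mathbf z})$ and $\mathrm{Col}(\bar{\mathbf z}')$.

The forms $f_S$ and $f'_S$ are congruent modulo $2$. They are eigenforms for the full Hecke algebra at a common odd level $N_1$, and they define the same maximal ideal $\mathfrak m$. Write $f_S=\sum_db_df(d\tau)$, with $d$ odd and $b_d\in\mathbb Z$. Let $\alpha_d$ be the degeneracy map $\tau\mapsto d\tau$, and put
$$\pi_S=\sum_db_dd^{-1}\pi_*\alpha_{d*}:H_1(X_0(N_1),\mathbb Z_2)\to T .$$
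This map is Galois-equivariant. On integral cycles it satisfies $\int_{\pi_S\delta}\omega=c_\pi\int_\delta2\pi if_S\,d\tau$, so $\bar\pi_S$ factors through $H_1/\mathfrak mH_1$.

As $N_1$ is odd, the path $\{0,x\}$ is closed on $X_0(N_1)$ for $x\in A$. As $c_\pi$ is odd, §4.1 gives
$$\mathrm{Col}(\bar{\mathbf z})(x)=\bar\varrho\big(\bar\pi_S\{0,x\}\big),$$
and likewise for $E'$. In particular $\bar\pi_S$ and $\bar\pi'_S$ are nonzero.

The level is odd, and $E[2]$ is absolutely irreducible and non-scalar on $G_{\mathbb Q_2}$. By the multiplicity one theorem [5, Prop. 2.4], $H_1/\mathfrak mH_1$ has dimension $2$. So $\iota\bar\pi_S$ and $\bar\pi'_S$ are two Galois isomorphisms from it onto $E'[2]$, and they must coincide. Hence $\mathrm{Col}(\bar{\mathbf z})=\mathrm{Col}(\bar{\mathbf z}')$. This completes the proof of Theorem 3.2.2. ∎

## 6. Order and growth of the Shafarevich–Tate group

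**6.1. Real abelian $2$-extensions.**

**6.1.1. Theorem.** *Let $E$ be as in Theorem 3.2.2, and let $K$ be a real abelian field of $2$-power degree. Then $\mathrm{Sel}_{2^\infty}(E/K)$ is finite if and only if $L(E/K,1)\ne0$. In that case*
$$\#Ш(E/K)[2^\infty]\ \sim\ \frac{\sqrt{d_K}\,L(E/K,1)}{\Omega^{[K:\mathbb Q]}\,\mathrm{Tam}(E/K)} .$$

*Proof.* Nonvanishing implies finiteness by [13, 14.2]. Conversely, suppose the Selmer group is finite, and take $F=K\mathbb Q_\infty$. By Theorem 3.2.2, Proposition 2.2.1 holds with $\mathbf z_K$ in place of $\mathbf w_K$. Its left side is then $\sqrt{d_K}\,L_S(E/K,1)/\Omega^{[K:\mathbb Q]}$. This gives both the nonvanishing and the formula. ∎

Since $E(K)[2]=0$, this is the $2$-part of the Birch and Swinnerton-Dyer formula for $E/K$.

**6.2. The supersingular tower.** Suppose that $E$ is supersingular at $2$. Put
$$\theta_n=\sum_{m\in(\mathbb Z/2^{n+2})^\times/\pm1}[m/2^{n+2}]\,\sigma_m .$$
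By 4.1.2, its image in $\mathbb F_2[X]/X^{2^n}$ is nonzero for large $n$. Let $\lambda_n$ be its order of vanishing at $X=0$. Relation (5) gives
$$\theta_n\equiv X^{2^{n-2}}\theta_{n-2}\bmod(2,X^{2^{n-1}}).$$
So $\lambda_n=2^{n-2}+\lambda_{n-2}<2^{n-1}$ for large $n$. Thus $\lambda_n-2^n/3$ eventually takes one value $\lambda_+$ for even $n$ and one value $\lambda_-$ for odd $n$. Both are computed from finitely many modular symbols.

**6.2.1. Theorem.** *Suppose that $E$ is supersingular at $2$ and that $L(E/\mathbb Q_n,1)\ne0$ for all $n$. There is a rational number $\nu$ such that, for large $n$,*
$$\mathrm{ord}_2\#Ш(E/\mathbb Q_n)[2^\infty]=\frac{2^{n+1}}3+\lambda_+\Big\lfloor\frac n2\Big\rfloor+\lambda_-\Big\lfloor\frac{n+1}2\Big\rfloor+\nu .$$

*Proof.* If $\chi$ has order $2^n\geq 2$, then $\chi(\theta_n)=\tau(\chi)L(E,\bar\chi,1)/\Omega$, where $\tau(\chi)$ is the Gauss sum. Since $\lambda_n<2^{n-1}$, the product of the $\chi(\theta_n)$ over these characters has valuation $\lambda_n$. The numbers $\mathrm{Tam}(E/\mathbb Q_n)$ are eventually constant. By 6.1.1 and the conductor–discriminant formula, the left side increases by $\lambda_n$ from level $n-1$ to level $n$. Summing gives the result. ∎

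This is the formula of [19, 5.1.1] for $p=2$, with the arithmetic invariants identified with the analytic ones.

**Example.** Every curve $y^2+y=x^3+ax^2+bx+c$ with $a,b,c\in\mathbb Z$ has good supersingular reduction at $2$, so it satisfies the main conjecture there. This applies to the curves $37A$, $43A$, $91A$ and $1909A$ studied in [19], and to the rank $3$ curve $y^2+y=x^3-7x+6$. No computation of points or regulators is needed.
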